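# Feedback stabilization and global existence for nonlinear gravity–capillary water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the periodic water-wave equations with surface tension, in any dimension and any depth, with a pressure acting on part of the free surface. Under the geometric control condition, a bounded linear feedback stabilizes the full quasilinear system at any prescribed exponential rate. Under the same condition, the classical damper $P=\beta(x)\partial_t\eta$ gives exponential stability. For any nonzero damping coefficient, small smooth solutions are global and decay algebraically. Earlier nonlinear decay theorems assumed that the solution exists and stays small. Here the hypotheses concern only the initial data.

## 1. Introduction

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ with $d\ge1$, and let $h\in(0,\infty]$ be the depth. With surface tension normalized to $1$, the water-wave equations are

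$$
\begin{cases}
\partial_t\eta=G(\eta)\psi,\\[2pt]
\partial_t\psi+g\eta-\operatorname{div}\dfrac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}+\dfrac12|\nabla\psi|^2-\dfrac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}=-P .
\end{cases}\tag{1.1}
$$

Here $P$ is the external pressure, and $G(\eta)$ is the Dirichlet–Neumann operator of $\{-h<y<\eta(x)\}$ with a Neumann condition at the bottom. The elevation $\eta$ has mean zero. The potential $\psi$ and the second equation are taken modulo constants.

The stabilization problem asks for a feedback law $P$, supported in a given open set $\omega$, that makes the rest state exponentially stable. We say that $\omega$ satisfies the *geometric control condition* (GCC) if every half-line $\{x+t\theta:t>0\}$, $\theta\in\mathbb S^{d-1}$, meets $\omega$. When $d=1$, every nonempty open set does.

### Previous results

- Alazard [1] studied $P=\beta\partial_t\eta$ for $d=1$, finite depth, even solutions and a particular class of cut-offs $\beta$. He proved exponential decay of the energy *as long as a regular solution exists and obeys explicit smallness bounds*. In §2.1 he raised the question of existence on arbitrarily long time intervals, and announced a lifespan $c/\varepsilon$ for data of size $\varepsilon$.
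- Ding and Zhao [8] recently removed evenness and allowed constant vorticity. Their theorem also assumes that the solution remains uniformly small in a Sobolev norm.
- Moon [14] proved local well-posedness for another localized damper.
- Gagnon, Hayat, Xiang and Zhang [9] obtained arbitrary decay rates for the *linearized* equation with $d=1$, using two scalar controls. Linear damped models are studied in [4, 11].
- Local exact controllability of (1.1) by open-loop controls is due to Alazard, Baldi and Han-Kwan [2] for $d=1$, and to Zhu [19] for all $d$ under GCC.

To my knowledge, three things were open for (1.1): global existence under a localized feedback, feedback stabilization at an arbitrary rate, and any feedback stabilization for $d\ge2$.

### New results

Write $g=g_+-g_-$ with $g_\pm=\max(\pm g,0)$, and define

$$
a=(g_++|D|^2)^{1/2},\qquad \ell=(|D|\tanh(h|D|))^{1/2},\qquad U=(a\eta,\ell\psi),
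$$

where $\ell=|D|^{1/2}$ if $h=\infty$. Let $X^\sigma$ be the space of mean-zero functions in $H^\sigma(\mathbb T^d;\mathbb R^2)$. Then

$$\|U\|_\sigma\simeq\|\eta\|_{H^{\sigma+1}}+\|\psi\|_{H^{\sigma+1/2}/\mathbb R}.$$

Throughout, $s=3m/2$ with $m\in\mathbb N$ and $s>d+4$.

**Theorem 1 (rapid stabilization).** *Let $g\in\mathbb R$ and $\lambda>0$, and let $\omega$ satisfy GCC. There is a linear operator $\mathcal K$, bounded from $X^\sigma$ to $H^{\sigma+1/2}$ for every $\sigma$ and with values supported in $\omega$, with the following property. There are $\varepsilon,C>0$ such that, if $\|U^{\rm in}\|_s\le\varepsilon$, then (1.1) with $P=\mathcal KU$ and $U(0)=U^{\rm in}$ has a unique solution $U\in C([0,\infty);X^s)$, and*

$$\|U(t)\|_s\le Ce^{-\lambda t}\|U^{\rm in}\|_s\qquad(t\ge0).\tag{1.2}$$

Negative $g$ is allowed, so the feedback also suppresses the Rayleigh–Taylor instability.

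**Theorem 2 (the classical damper).** *Let $g\ge0$, $0\le\beta\in C^\infty(\mathbb T^d)$ and $P=\beta\,\partial_t\eta$.*

*(a) If $\{\beta>0\}$ satisfies GCC, then all sufficiently small data in $X^s$ give a unique solution in $C([0,\infty);X^s)$, and (1.2) holds for some $C,\lambda>0$.*

*(b) Assume only that $\beta\not\equiv0$. Let $k\ge2$ be an integer and $s>d+12k+10$. Then all sufficiently small data in $X^s$ give a unique solution in $C([0,\infty);X^s)$, and*

$$\|U(t)\|_s+(1+t)^k\|U(t)\|_{s-6k-3}\le C\|U^{\rm in}\|_s .$$

When $d=1$ and $\beta$ is even, uniqueness shows that evenness is preserved. After rescaling, part (a) therefore gives global small smooth solutions in the tank of [1], with no restriction on the shape of the cut-off.

The next result shows that GCC is necessary for (1.2), apart from borderline cases.

**Theorem 3.** *Suppose that some straight line stays at positive distance from $\omega$. Then there are no $\varepsilon,C,\lambda>0$ such that every datum with $\|U^{\rm in}\|_s\le\varepsilon$ admits a pressure $P\in L^1_{\rm loc}([0,\infty);L^2)$ supported in $\omega$ and a solution in $C([0,\infty);X^s)$ satisfying (1.2).*

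We need more regularity than the conditional results [1, 8], and our smallness thresholds are not explicit. Pure gravity waves are not covered.

### Method

The starting point is Nguyen's treatment [15] of Gramian feedbacks, which builds on [12, 17]. If a coercive operator $Q$ satisfies

$$AQ+QA^*+2\lambda Q\le\gamma BB^*,\tag{1.3}$$

then $\langle Q^{-1}y,y\rangle$ is a Lyapunov function for $y'=Ay-\gamma BB^*Q^{-1}y$. It remains one under small nonlinear perturbations that lose no derivatives.

The nonlinearity of (1.1) loses $3/2$ derivatives. We overcome this by solving (1.3) with two Gramians, one for the geodesic flow and a smoothing one for the linearized group. They are arranged so that $Q^{-1}-I$ is a microlocal *momentum*. The Hamiltonian structure cancels the derivative loss for such operators (Lemma 2). The identity part of $Q^{-1}$ is then replaced by the Hessian of the Hamiltonian.

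Momentum multipliers appear in [1] and go back to Morawetz. Energy estimates for time derivatives are classical [7] and were used for capillary waves in [16]. The proof of Theorem 2(b) couples a bounded high norm with a decaying low norm, as in [10]. Theorem 3 uses wave packets in the manner of Ralston; Zhu [19] proved a linear counterpart on $\mathbb T^2$.

### Conventions

We write $\Lambda=\langle D\rangle$, and $\langle\cdot,\cdot\rangle$ is the real $L^2$ product. An operator has *order $j$* if it is bounded from $H^\sigma$ to $H^{\sigma-j}$ for all $\sigma$. The class $\Psi^j$ consists of real pseudodifferential operators with symbols in $S^j_{1,0}$. When they act on $X^\sigma$, we compress them to mean-zero functions, which changes them by smoothing operators. The multipliers $a^{-1}$ and $\ell^{-1}$ are set to zero at $\xi=0$.

"Analytic" means given near $0$ by a norm-convergent power series. We fix $r=d/2+17/8$, so that

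$$d/2+2<r<s/2 .$$

## 2. The Hamiltonian structure

Let

$$\mathcal H=\int_{\mathbb T^d}\Big(\tfrac12\psi G(\eta)\psi+\tfrac12g_+\eta^2+\sqrt{1+|\nabla\eta|^2}-1\Big)dx .$$

Let $\Gamma(U)$ be its $L^2$ gradient with respect to $U$, and let $S(U)=\Gamma'(U)$ be its Hessian, which is symmetric. Put

$$
\Omega=a\ell,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad A_0=\Omega J,\qquad RW=(0,g_-\ell a^{-1}w_1),\qquad A=A_0+R .
$$

The operator $A_0$ is skew-adjoint and elliptic of order $3/2$, and $R$ has order $-1/2$. By Zakharov's Hamiltonian formulation [18], (1.1) reads

$$\partial_tU=A_0\Gamma(U)+RU-(0,\ell P).\tag{2.1}$$

We use the classical shape-derivative formula ([13, Ch. 3], [3, §2.3]). Set

$$\mathsf B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad \mathsf V=\nabla\psi-\mathsf B\nabla\eta .$$

The derivative of $G(\eta)\psi$ in the direction $(\dot\eta,\dot\psi)=(a^{-1}w_1,\ell^{-1}w_2)$ is

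$$\zeta=G(\eta)(\dot\psi-\mathsf B\dot\eta)-\operatorname{div}(\mathsf V\dot\eta).$$

Let $\mathsf A$ be the Hessian of $v\mapsto\sqrt{1+|v|^2}$ at $v=\nabla\eta$. Differentiating $\Gamma$ gives

$$
S(U)W=\Big(a^{-1}\big[g_+\dot\eta-\operatorname{div}(\mathsf A\nabla\dot\eta)+\mathsf V\cdot(\nabla\dot\psi-\mathsf B\nabla\dot\eta)-\mathsf B\zeta\big],\ \ell^{-1}\zeta\Big).\tag{2.2}
$$

In particular, $\Gamma(0)=0$ and $S(0)=I$.

**Lemma 1.** *(i) For $\rho\ge r$ and $0\le\sigma\le\rho$, the maps $\Gamma:X^\rho\to X^\rho$ and $S:X^\rho\to\mathcal L(X^\sigma)$ are analytic.*

*(ii) For each scalar $p\in\Psi^1$ and $\|U\|_r$ small, $\|[p,S(U)]\|_{\mathcal L(X^0)}\le C_p\|U\|_r$.*

*Proof.* **A formula for $G$.** Fix $\vartheta\in C_c^\infty((-h,0])$ with $\vartheta(0)=1$. The change of variables $y=z+\vartheta(z)\eta(x)$ turns the Dirichlet integral into $\int(I+C_\eta)\nabla_{x,z}\phi\cdot\nabla_{x,z}\phi$, where

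$$
I+C_\eta=\begin{pmatrix}(1+\vartheta'\eta)I_d&-\vartheta\nabla\eta\\-\vartheta\nabla\eta^{T}&\dfrac{1+\vartheta^2|\nabla\eta|^2}{1+\vartheta'\eta}\end{pmatrix}.
$$

Let $\mathsf E\psi$ be the gradient of the harmonic extension of $\psi$ to the flat strip. This is an $L^2_z$-valued Fourier multiplier, with symbol

$$\mathsf E(\xi)=(i\xi e_\xi,\partial_ze_\xi),\qquad e_\xi(z)=\frac{\cosh(|\xi|(z+h))}{\cosh(|\xi|h)},$$

where $e_\xi=e^{|\xi|z}$ if $h=\infty$. For $|\xi|\ge1$ we have $\|\mathsf E(\xi)\|\lesssim|\xi|^{1/2}$ and $\|\nabla_\xi\mathsf E(\xi)\|\lesssim|\xi|^{-1/2}$.

Let $\mathsf P$ be the orthogonal projection, in $L^2$ of the strip, onto the closure of the gradients of $H^1$ functions vanishing at $z=0$. It is also a Fourier multiplier. Its symbol $\mathsf P(\xi)$ projects onto the closure of $\{(i\xi\phi,\phi'):\phi(0)=0\}$. Comparing $(i\xi\phi,\phi')$ with $(i\xi'\phi,\phi')$ gives, for $\xi,\xi'\neq0$,

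$$\|\mathsf P(\xi)-\mathsf P(\xi')\|\le|\xi-\xi'|\big(|\xi|^{-1}+|\xi'|^{-1}\big).$$

The gradient $\Xi$ of the flattened potential satisfies $\Xi-\mathsf E\psi\in\operatorname{ran}\mathsf P$ and $\mathsf P(I+C_\eta)\Xi=0$. Since $\mathsf P\mathsf E=0$, this gives $(I+\mathsf PC_\eta)\Xi=\mathsf E\psi$. By Green's formula,

$$G(\eta)=\mathsf E^*(I+C_\eta)(I+\mathsf PC_\eta)^{-1}\mathsf E.\tag{2.3}$$

**Analyticity of $\Gamma$.** Since $H^\rho$ is an algebra, $\eta\mapsto C_\eta$ is analytic from $H^{\rho+1}$ to $\mathcal L(L^2_zH^\rho)$, and it vanishes at $0$. By (2.3), $G(\eta)$ is analytic with values in $\mathcal L(H^{\rho+1/2},H^{\rho-1/2})$. The expressions in (1.1) then show that $\Gamma:X^\rho\to X^\rho$ is analytic. Hence so is $S:X^\rho\to\mathcal L(X^\rho)$.

**Commutators.** Let $p$ act in the variable $x$, and set

$$|T|_{\sigma,\sigma'}=\|T\|_{H^\sigma\to H^{\sigma'}}+\|T\|_{H^{\sigma+1}\to H^{\sigma'+1}}+\|[p,T]\|_{H^\sigma\to H^{\sigma'}} .$$

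These norms are complete, and submultiplicative under composition. Expand $p=\sum_{k\in\mathbb Z^d}e^{ik\cdot x}p_k(D)$. There is a rapidly decreasing sequence $c_k$ with $|p_k(\xi)|\le c_k\langle\xi\rangle$ and $|p_k(\xi)-p_k(\xi')|\le c_k|\xi-\xi'|$. We need two facts.

First, let $T(D)$ be an operator-valued multiplier whose symbol is $O(\langle\xi\rangle^j)$ and whose first differences are $O(\langle\xi\rangle^{j-1})$. Then $|T(D)|_{\sigma,\sigma-j}<\infty$, because

$$[p,T(D)]=\sum_ke^{ik\cdot x}\big(T(D)-T(D+k)\big)p_k(D).$$

This applies to $\mathsf E$, $\mathsf E^*$, $\mathsf P$, $\nabla$, $a^{-1}$ and $\ell^{-1}$.

Second, for multiplication by a function $f$, the Fourier matrix of $[p_k(D),f]$ is bounded by $c_k|\xi-\xi'||\hat f(\xi-\xi')|$. Young's inequality gives, for $|\sigma|\le1/2$,

$$|f|_{\sigma,\sigma}\lesssim\sum_\xi\langle\xi\rangle^{3/2}|\hat f(\xi)|\lesssim\|f\|_{H^{r-1/2}} .$$

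Apply the second fact to $C_\eta$, uniformly in $z$. By (2.3) and the Neumann series, $G(\eta)$ is analytic in $U\in X^r$ for the norm $|\cdot|_{1/2,-1/2}$. The coefficients $\mathsf A,\mathsf B,\mathsf V$ are analytic with values in $H^{r-1/2}$. For $W\in X^0$, every multiplication in (2.2) and in $\zeta$ can be performed in $H^{1/2}$, $L^2$ or $H^{-1/2}$. Therefore $S(U)$ is analytic in $U\in X^r$ for the norm $|\cdot|_{0,0}$.

Since $[p,S(0)]=0$, this proves (ii). It also proves (i) for $\sigma=0$. Interpolating the Taylor coefficients of $S$ between $\sigma=0$ and $\sigma=\rho$ completes (i). ∎

**Definition.** A symmetric operator $Y$ on $X^0$ is *of momentum type* if $Y=nJ+Y'$, where $n\in\Psi^{-1/2}$ is scalar and antisymmetric and $Y'$ has order $-3/2$.

The quadratic form in the next lemma has order one by naive counting. The lemma shows that it has order zero.

**Lemma 2.** *If $Y$ is of momentum type, $\|U\|_r$ is small and $W\in X^{3/2}$, then*

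$$|\langle YW,A_0(S(U)-I)W\rangle|\le C_Y\|U\|_r\|W\|_0^2 .$$

*Proof.* Put $\Sigma=S(U)-I$, so that $\|\Sigma\|_{\mathcal L(X^0)}\lesssim\|U\|_r$. The contribution of $Y'$ obeys the bound because $A_0Y'$ has order zero. Since $J$ is orthogonal,

$$\langle nJW,\Omega J\Sigma W\rangle=\langle\Omega nW,\Sigma W\rangle .$$

Write $\Omega n=p+\frac12[\Omega,n]$. The commutator has order zero, and $p=\frac12(\Omega n+n\Omega)\in\Psi^1$ is scalar and antisymmetric. As $\Sigma$ is symmetric,

$$\langle pW,\Sigma W\rangle=\tfrac12\langle[\Sigma,p]W,W\rangle .$$

Lemma 1(ii) concludes the proof. ∎

## 3. Two Gramians

Let $\omega$ satisfy GCC. By compactness of $\mathbb T^d\times\mathbb S^{d-1}$, there is a real $\chi\in C_c^\infty(\omega)$ such that $\{\chi\ne0\}$ satisfies GCC. Define the operators of order zero

$$Bv=(0,\ell\chi\Lambda^{-1/2}v),\qquad B^*W=\Lambda^{-1/2}\chi\ell w_2 .$$

Then $BB^*=\operatorname{diag}(0,\chi^2)$ modulo $\Psi^{-1}$.

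**Lemma 3.** *There are an operator $Y_0$ of momentum type, a constant $c_0>0$ and a compact symmetric operator $T_0$ such that $[A_0,Y_0]$ is bounded on $X^0$ and*

$$[A_0,Y_0]\le-2c_0I+2BB^*+T_0 .$$

*Proof.* Consider the Gramian of the geodesic flow,

$$q(x,\theta)=\int_0^\infty e^{-t}\chi(x+t\theta)^2\,dt .$$

It is smooth, it is strictly positive by GCC, and it satisfies $\theta\cdot\nabla_xq=q-\chi^2$. Its even and odd parts in $\theta$ therefore satisfy, for some $c_0>0$,

$$\theta\cdot\nabla_xq_{\rm o}=q_{\rm e}-\chi^2,\qquad q_{\rm e}\ge3c_0 .$$

Regard these as symbols of order zero by setting $\theta=\xi/|\xi|$. Let $n$ be the antisymmetric part of $\operatorname{Op}(\frac{2i}3|\xi|^{-1/2}q_{\rm o})$, with the symbol cut off near $\xi=0$. This operator is real because $q_{\rm o}$ is odd. Since $\Omega(\xi)=|\xi|^{3/2}$ modulo $S^{-1/2}$, symbolic calculus gives

$$[A_0,nJ]=-[\Omega,n]\,I=\operatorname{Op}(\chi^2-q_{\rm e})\,I\quad\bmod\Psi^{-1}.$$

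Let $J_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}$, so that $[J,J_1]=2\operatorname{diag}(1,-1)$. Set

$$Y_0=nJ-\tfrac12\chi\Omega^{-1}\chi J_1 .$$

Then

$$[A_0,Y_0]=-\operatorname{Op}(q_{\rm e})I+2BB^*\quad\bmod\Psi^{-1}.$$

Finally, $\operatorname{Op}(q_{\rm e})=2c_0+T^*T$ modulo $\Psi^{-1}$, where $T=\operatorname{Op}(\sqrt{q_{\rm e}-2c_0})$. ∎

Since $A$ commutes with $\Lambda$, we have $\|e^{tA}\|_{\mathcal L(X^\sigma)}\le e^{\|R\||t|}$ for all $\sigma$. For $\mu>\|R\|$, define the smoothing Gramian

$$Q_\mu=\int_0^\infty e^{-2\mu t}e^{-tA}B\Lambda^{-2}B^*e^{-tA^*}\,dt .$$

**Lemma 4.** *The operator $Q_\mu$ is nonnegative, has order $-2$, and satisfies*

$$AQ_\mu+Q_\mu A^*+2\mu Q_\mu=B\Lambda^{-2}B^*\le BB^*.\tag{3.1}$$

*For every compact symmetric $T$ and every $\delta>0$, there is $L>0$ with $T\le\delta I+LQ_\mu$.*

*Proof.* The sign and the order follow from the definition. Integrating the time derivative of the integrand gives (3.1).

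We show that $Q_\mu$ is injective. If $Q_\mu W=0$, then $\chi\ell(e^{-tA^*}W)_2=0$ for all $t\ge0$. Let $b(\xi)=\ell(\xi)^2(g+|\xi|^2)$. Taking the Laplace transform gives

$$\chi\,\ell\,(z^2+b(D))^{-1}(zw_2-\Omega w_1)=0$$

for large $\operatorname{Re}z$. By analytic continuation this holds outside a discrete set. The even and odd parts in $z$ vanish separately. Thus, for $f=\ell w_2$ and for $f=\ell\Omega w_1$, the meromorphic function $\tau\mapsto\chi(\tau+b(D))^{-1}f$ vanishes identically.

Taking residues, the projection of $f$ onto each eigenspace of $b(D)$ vanishes on $\{\chi\ne0\}$. This projection is a trigonometric polynomial because $b(\xi)\to\infty$, so it is zero. Hence $W=0$.

If the last assertion failed, there would be unit vectors $W_j$ with $\langle TW_j,W_j\rangle>\delta+j\langle Q_\mu W_j,W_j\rangle$. Then $Q_\mu^{1/2}W_j\to0$, so $W_j\rightharpoonup0$ by injectivity. Compactness gives $TW_j\to0$, a contradiction. ∎

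**Proposition 5.** *For every $\lambda>0$ there are $\gamma>0$ and a symmetric operator $Q\ge\frac34I$ of order zero such that $Q^{-1}-I$ is of momentum type and*

$$AQ+QA^*+2\lambda Q\le\gamma BB^*-I.\tag{3.2}$$

*Proof.* Let $\kappa=(\lambda+1)/c_0$ and

$$\widetilde Q=I+\kappa Y_0+\kappa^2Y_0^2\ge\tfrac34I .$$

The operators $R$, $Y_0$ and $[A_0,Y_0^2]$ are compact. By Lemma 3, there is a compact symmetric $T$ with

$$A\widetilde Q+\widetilde QA^*+2\lambda\widetilde Q\le-2I+2\kappa BB^*+T .$$

Fix $\mu>\max(\|R\|,\lambda+\frac12)$, and choose $L$ with $T\le I+LQ_\mu$. By (3.1),

$$AQ_\mu+Q_\mu A^*+2\lambda Q_\mu\le BB^*-Q_\mu .$$

Hence $Q=\widetilde Q+LQ_\mu$ satisfies (3.2) with $\gamma=2\kappa+L$.

The operator $Q-I$ has order $-1/2$. Iterating $Q^{-1}=I-(Q-I)Q^{-1}$ shows that $Q^{-1}$ is bounded on $X^\sigma$ for $\sigma\ge0$, and duality gives the same for $\sigma<0$. Moreover,

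$$Q(I-\kappa Y_0)=I-\kappa^3Y_0^3+LQ_\mu(I-\kappa Y_0).$$

Therefore $Q^{-1}-(I-\kappa Y_0)$ has order $-3/2$. ∎

## 4. A Lyapunov form near the rest state

Set $\mathcal DW=(0,\ell\beta\ell w_2)$ and $\mathcal A=A_0-\mathcal D$. The operator $\mathcal D$ is nonnegative and has order one. Thus $\mathcal A$ is dissipative, and it is elliptic of order $3/2$. Both closed-loop systems have the form

$$\partial_tU=F(U):=\mathcal A\Gamma(U)+KU,\qquad K\text{ of order zero}.\tag{4.1}$$

**Case I (Theorem 1).** Take $\beta=0$ and $M=Q^{-1}$, with $Q$ from Proposition 5. Define

$$\mathcal KU=\gamma\,\chi\Lambda^{-1}\chi\,\ell\,(MU)_2 .$$

This operator has the support and mapping properties stated in Theorem 1. With $P=\mathcal KU$, equation (2.1) becomes (4.1) with $K=R-\gamma BB^*M$.

**Case II (Theorem 2).** Here $R=0$ and $\partial_t\eta=\ell\,\Gamma(U)_2$. So (2.1) becomes (4.1) with $K=0$.

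**Proposition 6.** *In the settings of Theorems 1 and 2(a), there are a bounded symmetric operator $Y$ and constants $c,\alpha>0$ with the following property. For $\|U\|_r$ small, $\mathcal M(U):=S(U)+Y\ge cI$, and*

$$2\langle\mathcal M(U)W,F'(U)W\rangle\le-\alpha\langle\mathcal M(U)W,W\rangle\qquad(W\in X^{3/2}).\tag{4.2}$$

*In the setting of Theorem 1, $\alpha>2\lambda$.*

*Proof.* Write $S=S(U)=I+\Sigma$.

In Case I, take $Y=M-I$, so that $\mathcal M=M+\Sigma$ is coercive. Since $\langle SW,A_0SW\rangle=0$,

$$
\langle\mathcal MW,F'(U)W\rangle=\langle MW,(A_0+K)W\rangle+\langle YW,A_0\Sigma W\rangle+\langle\Sigma W,KW\rangle .
$$

By Lemmas 1 and 2, the last two terms are $O(\|U\|_r\|W\|_0^2)$. Testing (3.2) on $MW$ gives

$$2\langle MW,(A_0+K)W\rangle\le-2\lambda\langle MW,W\rangle-\|MW\|_0^2 .$$

For small $\|U\|_r$, this proves (4.2) with some $\alpha>2\lambda$.

In Case II, apply Section 3 with $\omega=\{\beta>0\}$, and scale $\chi$ so that $\chi^2\le\beta$. Choose $L$ with $T_0\le c_0I+LQ_{1/2}$. The operator $Y_1=Y_0+LQ_{1/2}$ is of momentum type. By Lemmas 3 and 4,

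$$[A_0,Y_1]\le-c_0I+(2+L)BB^* .$$

Take $Y=-\delta Y_1$ with $0<\delta<1$, and put $N=\|\sqrt\beta\,\ell(SW)_2\|_{L^2}$. Then

$$2\langle SW,\mathcal ASW\rangle=-2N^2,\qquad 2\langle YW,A_0W\rangle=\delta\langle[A_0,Y_1]W,W\rangle .$$

Since $\ell Y_1$ has order zero and $\chi^2\le\beta$, we also have

$$|\langle YW,\mathcal DSW\rangle|\le C\delta N\|W\|_0,\qquad \|B^*W\|_{L^2}\le N+C\|U\|_r\|W\|_0 .$$

Together with Lemma 2, these give

$$
2\langle\mathcal MW,F'(U)W\rangle\le-2N^2-\delta c_0\|W\|_0^2+C\delta\big(N^2+N\|W\|_0\big)+C\|U\|_r\|W\|_0^2 ,
$$

with $C$ independent of $\delta$. Choose first $\delta$ small and then $\|U\|_r$ small. The right side is then at most $-\frac12\delta c_0\|W\|_0^2$, and $\mathcal M\ge\frac12I$. ∎

## 5. The Cauchy problem

This section applies to any equation of the form (4.1) and does not use GCC.

### Time derivatives

For $\nu\in\mathbb N\cup\{\infty\}$, let $\Pi$ be the projection onto frequencies $|\xi|\le\nu$. On the range of $\Pi$, put

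$$F_\nu(U)=\Pi\mathcal A\Pi\,\Gamma(U)+\Pi KU .$$

We define functions $U_k$ of $U$ by formally differentiating $\partial_tU=F_\nu(U)$ in time:

$$U_0=U,\qquad U_{k+1}=F_\nu'(U)U_k+\Pi\mathcal A\Pi\,\Theta_k.\tag{5.1}$$

Here $\Theta_0=\Gamma(U)-S(U)U$ and $\Theta_1=0$. For $k\ge2$, $\Theta_k$ is the linear combination, given by Faà di Bruno's formula, of the terms

$$\Gamma^{(j)}(U)[U_{k_1},\dots,U_{k_j}],\qquad j\ge2,\quad k_1\ge\dots\ge k_j\ge1,\quad k_1+\dots+k_j=k .$$

Let $s_k=s-3k/2$, so that $s_m=0$.

**Lemma 7.** *For $0\le k\le m$, the map $U\mapsto U_k$ is analytic from $\Pi X^s$ to $X^{s_k}$. Uniformly in $\nu$, for $U,\widetilde U$ small in $\Pi X^s$,*

$$\sum_{k=0}^m\|U_k-\widetilde U_k\|_0\simeq\|U-\widetilde U\|_s,\tag{5.2}$$

$$\|U_1\|_r\lesssim\|U\|_{r+s/2},\qquad\|\Theta_k\|_{3/2}\lesssim\|U\|_{r+s/2}\|U\|_s\quad(0\le k\le m).\tag{5.3}$$

*Proof.* By Lemma 1, for $0\le\sigma\le s$,

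$$\|\Gamma^{(j)}(U)[W_1,\dots,W_j]\|_\sigma\lesssim\|W_1\|_\sigma\prod_{i\ge2}\|W_i\|_{\max(\sigma,r)}.\tag{5.4}$$

Consider a term of $\Theta_k$ with $2\le k\le m$. All its indices satisfy $k_i\le k-1$. For $i\ge2$ we also have $k_i\le m/2$, so $s_{k_i}\ge s/2>r$. Hence (5.4) applies with $\sigma=s_{k-1}$. By induction, $\Theta_k$ is analytic into $X^{s_{k-1}}$ and $U_k$ is analytic into $X^{s_k}$. The radii and bounds are independent of $\nu$.

The map $U\mapsto U_k$ vanishes at $0$. Its derivative there is $\mathbb A^k$, where $\mathbb A=\Pi(\mathcal A+K)\Pi$. Since $A_0$ commutes with $\Pi$, for $W=\Pi W$ and $\sigma\ge0$ we have

$$\|W\|_{\sigma+3/2}\lesssim\|\mathbb AW\|_\sigma+\|W\|_{\sigma+1}.$$

By interpolation, the last norm can be replaced by $\|W\|_0$. Iterating gives $\|W\|_s\simeq\sum_{k\le m}\|\mathbb A^kW\|_0$. The nonlinear part of $U\mapsto(U_k)_{k\le m}$ has a small Lipschitz constant near $0$, so (5.2) follows.

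The same induction, started in $X^{r+s/2}$, gives $\|U_k\|_r\lesssim\|U\|_{r+s/2}$ for $k\le m/2$. Now (5.3) follows from (5.4) with $\sigma=3/2$, since $k_1\le m-1$. For $k=0$, use $\Theta_0=-\int_0^1\tau\,\Gamma''(\tau U)[U,U]\,d\tau$. ∎

The next lemma justifies energy estimates for the highest time derivative.

**Lemma 8.** *Let $\mathcal I$ be an open interval, and let $U\in C^1(\mathcal I;X^r)$ take small values. Suppose that $W,f\in L^\infty(\mathcal I;X^0)$ satisfy $\partial_tW=F'(U)W+f$. Then $W\in C(\mathcal I;X^0)$. If (4.2) holds along $U$ for some bounded symmetric $Y$ and some $\alpha\in\mathbb R$, then, in the sense of distributions,*

$$\frac d{dt}\langle\mathcal MW,W\rangle\le-\alpha\langle\mathcal MW,W\rangle+\langle(\partial_tS)W,W\rangle+2\langle\mathcal MW,f\rangle.\tag{5.5}$$

*Proof.* Work on compact subintervals. Let $\varrho_\delta$ be a mollifier in time, and set $W_\delta=S^{-1}(\varrho_\delta*(SW))$. Then

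$$\mathcal ASW_\delta=\varrho_\delta'*W-\varrho_\delta*(KW+f)$$

is continuous in $X^0$. By ellipticity, $W_\delta\in C(X^{3/2})\cap C^1(X^0)$. Moreover,

$$\partial_tW_\delta-\mathcal ASW_\delta=\varrho_\delta*(KW+f)+\partial_t\big([S^{-1},\varrho_\delta*]\,SW\big).$$

The last term is an integral operator applied to $SW$, with kernel

$$\big(S^{-1}(t)-S^{-1}(\tau)\big)\varrho_\delta'(t-\tau)+(\partial_tS^{-1})(t)\varrho_\delta(t-\tau).$$

These operators are uniformly bounded on $L^2_tX^0$ and tend to zero on $C^1$ functions. Hence they tend to zero strongly (Friedrichs' lemma). Setting $f_\delta=\partial_tW_\delta-F'(U)W_\delta$, we obtain $(W_\delta,f_\delta)\to(W,f)$ in $L^2_{\rm loc}X^0$.

For $Z=W_\delta-W_{\delta'}$, dissipativity of $\mathcal A$ gives

$$\frac d{dt}\langle SZ,Z\rangle\le C\|Z\|_0^2+\|f_\delta-f_{\delta'}\|_0^2 .$$

Integrate this and average over the initial time. It follows that $W_\delta$ converges locally uniformly in $X^0$, so $W$ is continuous. Finally, (5.5) holds for $(W_\delta,f_\delta)$ and passes to the limit. ∎

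### Local existence

**Proposition 9.** *If $\|U^{\rm in}\|_s$ is small, then (4.1) has a unique solution $U\in C([0,1];X^s)$ with $U(0)=U^{\rm in}$, and $\|U(t)\|_s\lesssim\|U^{\rm in}\|_s$. With $U_k$ defined by (5.1) for $\nu=\infty$,*

$$\partial_tU_k=F'(U)U_k+\mathcal A\Theta_k\qquad(0\le k\le m).\tag{5.6}$$

*Proof.* **Uniform bounds.** For finite $\nu$, solve the ordinary differential equation $\partial_tU^\nu=F_\nu(U^\nu)$ with datum $\Pi U^{\rm in}$. Then $U_k^\nu=\partial_t^kU^\nu$. By (5.2),

$$E^\nu:=\sum_{k=0}^m\langle S(U^\nu)U^\nu_k,U^\nu_k\rangle\simeq\|U^\nu\|_s^2 .$$

Dissipativity of $\Pi\mathcal A\Pi$, together with (5.1) and (5.3), gives $\frac d{dt}E^\nu\le CE^\nu$ while $U^\nu$ is small. For small data, $U^\nu$ therefore exists on $[0,2]$, and $E^\nu(t)\le e^{Ct}E^\nu(0)$ uniformly in $\nu$.

**The limit.** Each $U_k^\nu$ is bounded in $X^{s_k}$, and its time derivative is bounded in $X^{s_k-3/2}$. Along a subsequence, $U_k^\nu$ converges in $C([0,2];X^\sigma)$ for all $\sigma<s_k$, and weakly in $X^{s_k}$ at each time.

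Since $r<s/2$, Lemma 1 and (5.4) show that $S(U^\nu)$ converges in $\mathcal L(X^0)$ and that $\Theta_k^\nu$ converges in $X^0$. We may thus pass to the limit in (5.1) and in the equations. This gives a solution $U\in C^1([0,2];X^r)$ that is bounded in $X^s$ and satisfies (5.6).

**Continuity.** For $k<m$, $U_k$ is continuous in $X^0$. The function $U_m$ is weakly continuous, and it is strongly continuous on $(0,2)$ by Lemma 8.

At $t=0$, induction in (5.1) gives $U_k^\nu(0)\to U_k(0)$ strongly in $X^{s_k}$. Let $E$ be the expression $E^\nu$ evaluated on the limit $U$. Weak lower semicontinuity gives $E(t)\le e^{Ct}E(0)$. Since $S(U(t))$ is norm-continuous, it follows that

$$\limsup_{t\downarrow0}\langle S(U^{\rm in})U_m(t),U_m(t)\rangle\le\langle S(U^{\rm in})U_m(0),U_m(0)\rangle .$$

Together with weak continuity, this gives strong continuity at $0$. By (5.2), $U\in C([0,1];X^s)$.

**Uniqueness.** The difference $Z=U-\widetilde U$ of two small solutions satisfies

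$$\partial_tZ=\mathcal A\bar SZ+KZ,\qquad\bar S=\int_0^1S(\widetilde U+\tau Z)\,d\tau .$$

The operator $\bar S$ is symmetric, coercive and $C^1$ in time. Hence $\frac d{dt}\langle\bar SZ,Z\rangle\le C\|Z\|_0^2$, and $Z=0$ by Gronwall's lemma. Any continuous solution that agrees with $U$ at some time remains small for a short time afterwards. Uniqueness therefore holds among all solutions continuous in $X^s$. ∎

## 6. Proofs of the theorems

### Theorems 1 and 2(a)

Take $\mathcal M$ from Proposition 6, and define

$$\mathcal E(U)=\sum_{k=0}^m\langle\mathcal M(U)U_k,U_k\rangle .$$

By (5.2), $\mathcal E(U)\simeq\|U\|_s^2$ near $0$. By Lemma 1 and (5.3), along a small solution,

$$\|\partial_tS\|_{\mathcal L(X^0)}\lesssim\|U\|_{r+s/2},\qquad\|\mathcal A\Theta_k\|_0\lesssim\|U\|_{r+s/2}\|U\|_s .$$

Apply Lemma 8 to each equation (5.6) and sum. This gives

$$\frac d{dt}\mathcal E\le\big(-\alpha+C\|U\|_{r+s/2}\big)\mathcal E.\tag{6.1}$$

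For Theorem 2(a), set $\lambda=\alpha/4$, so that $\alpha>2\lambda$ in both cases. Since $r+s/2<s$, we obtain $\mathcal E(t)\le e^{-2\lambda t}\mathcal E(0)$ as long as $U$ stays in a fixed small ball of $X^s$.

For sufficiently small data, this estimate keeps $U$ well inside that ball. Proposition 9 can then be applied at times $1,2,\dots$. The solution is global and satisfies (1.2). ∎

### Theorem 2(b)

We use two published results.

* **Eigenfunctions on tori.** For every nonempty open $O\subset\mathbb T^d$, all Laplace eigenfunctions satisfy $\|\phi\|_{L^2}\le C_O\|\phi\|_{L^2(O)}$. This is the Schrödinger observability inequality of [5] applied to stationary states. For zero potential it goes back to Jaffard and Komornik.
* **Borichev–Tomilov [6].** Suppose that $\mathcal A$ generates a bounded semigroup on a Hilbert space, has no spectrum on $i\mathbb R$, and satisfies $\|(\mathcal A-i\tau)^{-1}\|\lesssim\langle\tau\rangle^2$. Then $\|e^{t\mathcal A}\mathcal A^{-1}\|\lesssim(1+t)^{-1/2}$.

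**Lemma 10.** *If $g\ge0$, $\beta\not\equiv0$, $\sigma\in\frac32\mathbb N$ and $k\in\mathbb N$, then*

$$\|e^{t\mathcal A}W\|_\sigma\lesssim(1+t)^{-k}\|W\|_{\sigma+3k}.$$

*Proof.* The operator $-\mathcal D$ is dissipative and $A_0$-bounded with relative bound zero. So $\mathcal A$, with domain $X^{3/2}$, generates a contraction semigroup and has compact resolvent. By ellipticity, the domain of $\mathcal A^j$ is $X^{3j/2}$.

Complexify, and suppose that $(\mathcal A-i\tau)W=f$ with $\tau\in\mathbb R$. Put $N=\|\sqrt\beta\,\ell w_2\|_{L^2}$. Then

$$N^2\le\|f\|_0\|W\|_0,\qquad\|(A_0-i\tau)W\|_{-1/2}\lesssim\|f\|_0+N .$$

Write $W=W'+W''$, where $W'$ is the projection onto the eigenspace of an eigenvalue of $A_0$ nearest to $i\tau$.

The eigenvalues of $A_0$ are $\pm i\Omega(\xi)$. The quantity $|\xi|^2$ is an integer, and $d\Omega/d(|\xi|^2)\gtrsim|\xi|^{-1/2}$. Hence every eigenvalue occurring in $W''$ satisfies $|\pm\Omega(\xi)-\tau|\gtrsim|\xi|^{-1/2}$. If $\Omega(\xi)\ge2|\tau|$, it also satisfies $|\pm\Omega(\xi)-\tau|\ge\Omega(\xi)/2$. In all cases $|\xi|\lesssim\langle\tau\rangle\,|\pm\Omega(\xi)-\tau|$. Therefore

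$$\|W''\|_{1/2}\lesssim\langle\tau\rangle(\|f\|_0+N).$$

We have $W'=(1,\pm i)\phi$ for a Laplace eigenfunction $\phi$. The eigenfunction estimate gives

$$\|W'\|_0\lesssim\|\sqrt\beta\,\ell w_2'\|_{L^2}\lesssim N+\|W''\|_{1/2}.$$

Thus $\|W\|_0\lesssim\langle\tau\rangle\big(\|f\|_0+\|f\|_0^{1/2}\|W\|_0^{1/2}\big)$, and so $\|W\|_0\lesssim\langle\tau\rangle^2\|f\|_0$.

As the resolvent is compact, there is no spectrum on $i\mathbb R$. The lemma follows from [6] and the identity $e^{t\mathcal A}\mathcal A^{-2k}=(e^{t\mathcal A/(2k)}\mathcal A^{-1})^{2k}$. ∎

We now prove Theorem 2(b). Let $\sigma=s-6k-3\in\frac32\mathbb N$. Since $2s$ is an integer, the hypothesis on $s$ gives $\sigma\ge r+s/2$.

Dissipativity gives (4.2) with $Y=0$ and $\alpha=0$. The derivation of (6.1) then shows that, as long as the solution is small,

$$\|U(t)\|_s\le C\|U^{\rm in}\|_s\exp\Big(C\int_0^t\|U(\tau)\|_\sigma\,d\tau\Big).\tag{6.2}$$

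Note that $\sigma+3k+\frac32=\frac12(\sigma+s)$. By Lemma 1 and interpolation,

$$\|\mathcal A(\Gamma(U)-U)\|_{\sigma+3k}\lesssim\|U\|_{(\sigma+s)/2}^2\le\|U\|_\sigma\|U\|_s .$$

Suppose that $\|U\|_s\le\delta$ on $[0,T]$, and let $Z=\sup_{t\le T}(1+t)^k\|U(t)\|_\sigma$. Duhamel's formula and Lemma 10 give

$$\|U(t)\|_\sigma\lesssim(1+t)^{-k}\|U^{\rm in}\|_s+\delta Z\int_0^t(1+t-\tau)^{-k}(1+\tau)^{-k}\,d\tau .$$

Since $k\ge2$, the integral is $O((1+t)^{-k})$. For $\delta$ small, we obtain $Z\lesssim\|U^{\rm in}\|_s$. Then (6.2) gives $\|U(t)\|_s\lesssim\|U^{\rm in}\|_s$ on $[0,T]$, with constants independent of $T$.

For small data this improves the assumed bound to $\delta/2$. Proposition 9 and a continuity argument complete the proof. ∎

### Theorem 3

Let the line be $x_0+\mathbb R\theta$ with $|\theta|=1$. Choose $\xi_j\in\mathbb Z^d$ with $\xi_j=j\theta+O(1)$, and a nonzero bump function $\varphi\ge0$ supported close to $x_0$. Set

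$$f_j(t,x)=e^{i(\xi_j\cdot x-t\Omega(\xi_j))}\varphi\big(x-t\nabla\Omega(\xi_j)\big).$$

The vector $\nabla\Omega(\xi_j)$ lies within $O(j^{-1/2})$ of $\mathbb R\theta$. Hence, for fixed $T$ and large $j$, $f_j$ vanishes near $\overline\omega$ for $0\le t\le T$.

Let $\Phi_j=c_j(1,-i)\,\ell^{-1}\Delta f_j$, with $c_j$ chosen so that $\|\Phi_j(t)\|_{-s}=1$. This norm does not depend on $t$. We have $A_0\Phi_j=-i\Omega\Phi_j$ and, for all $k\in\mathbb Z^d$,

$$|\Omega(\xi_j+k)-\Omega(\xi_j)-k\cdot\nabla\Omega(\xi_j)|\lesssim j^{-1/2}|k|^2 .$$

Since $\hat\varphi$ decreases rapidly and $R$ has order $-1/2$, it follows that

$$\|(\partial_t+A^*)\Phi_j\|_{-s}\lesssim j^{-1/2}.$$

Extend the pairing bilinearly to complex functions. For every $P$ supported in $\omega$,

$$\langle(0,\ell P),\Phi_j\rangle=-ic_j\langle P,\Delta f_j\rangle=0 .$$

Suppose that the constants $\varepsilon,C,\lambda$ of the theorem exist. Choose a nonzero real datum, of arbitrarily small size, with $|\langle U^{\rm in},\Phi_j(0)\rangle|\ge\frac12\|U^{\rm in}\|_s$. Pair (2.1) with $\Phi_j$ and integrate over $[0,T]$. Using (1.2) and $\|\Gamma(U)-U\|_s\lesssim\|U\|_s^2$, we obtain

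$$\tfrac12\le Ce^{-\lambda T}+C'Tj^{-1/2}+C_jT\|U^{\rm in}\|_s .$$

Take $T$ large, then $j$ large, and then the datum small. This is a contradiction. ∎

## References

1. T. Alazard, *Stabilization of the water-wave equations with surface tension*, Ann. PDE 3 (2017), article 17; arXiv:1610.07917.
2. T. Alazard, P. Baldi, D. Han-Kwan, *Control of water waves*, J. Eur. Math. Soc. 20 (2018).
3. T. Alazard, N. Burq, C. Zuily, *On the water-wave equations with surface tension*, Duke Math. J. 158 (2011).
4. T. Alazard, J. Marzuola, J. Wang, *Damping for fractional wave equations and applications to water waves*, arXiv:2308.09288.
5. N. Anantharaman, F. Macià, *Semiclassical measures for the Schrödinger equation on the torus*, J. Eur. Math. Soc. 16 (2014).
6. A. Borichev, Y. Tomilov, *Optimal polynomial decay of functions and operator semigroups*, Math. Ann. 347 (2010).
7. C. Dafermos, W. Hrusa, *Energy methods for quasilinear hyperbolic initial-boundary value problems. Applications to elastodynamics*, Arch. Ration. Mech. Anal. 87 (1985).
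8. Q. Ding, J.-C. Zhao, *Stabilization of gravity-capillary water waves with constant vorticity*, arXiv:2611.02570.
9. L. Gagnon, A. Hayat, S. Xiang, C. Zhang, *Fredholm backstepping for critical operators and application to rapid stabilization for the linearized water waves*, Ann. Inst. Fourier (2025); arXiv:2202.08321.
10. Y. Guo, I. Tice, *Almost exponential decay of periodic viscous surface waves without surface tension*, Arch. Ration. Mech. Anal. 207 (2013).
11. P. Kleinhenz, R. P. T. Wang, *Optimal backward uniqueness and polynomial stability of second order equations with unbounded damping*, arXiv:2310.19911.
12. V. Komornik, *Rapid boundary stabilization of linear distributed systems*, SIAM J. Control Optim. 35 (1997).
13. D. Lannes, *The Water Waves Problem*, American Mathematical Society, 2013.
14. G. Moon, *Local well-posedness of the gravity-capillary water waves system in the presence of geometry and damping*, arXiv:2201.04713.
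15. H.-M. Nguyen, *Stabilization of control systems associated with a strongly continuous group*, arXiv preprint, February 2024.
16. F. Rousset, N. Tzvetkov, *Transverse instability of the line solitary water-waves*, Invent. Math. 184 (2011).
17. J. M. Urquiza, *Rapid exponential feedback stabilization with unbounded control operators*, SIAM J. Control Optim. 43 (2005).
18. V. E. Zakharov, *Stability of periodic waves of finite amplitude on the surface of a deep fluid*, J. Appl. Mech. Tech. Phys. 9 (1968).
19. H. Zhu, *Control of three dimensional water waves*, Arch. Ration. Mech. Anal. 236 (2020); arXiv:1712.06130.
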